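\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\cN}{{\mathcal{N}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cQ}{{\mathcal{Q}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\cY}{{\mathcal{Y}}}
\newcommand{\cZ}{{\mathcal{Z}}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\bl}{\operatorname{bl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\pfend}{\hfill $\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Dade's Conjectures and the Character Triple Conjecture]{Dade's
Invariant and Extended Conjectures and the Character Triple Conjecture}
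\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, at every prime, Dade's extended projective conjecture holds
for all finite groups if and only if Sp\"ath's Character Triple Conjecture
does. Both reduce to the extended conjecture for central extensions of
almost simple groups. Outside one family of linear groups, the invariant
form of Dade's conjecture is enough for this reduction.
\end{abstract}

\maketitle

\section{Introduction}

Dade's conjectures \cite{Dade1}, \cite{Dade2}, \cite{Dade29} predict that
the irreducible characters of a given defect in a $p$-block can be counted
inside the normalizers of chains of $p$-subgroups. They come in forms of
increasing strength. The projective conjecture keeps track of a central
character. The invariant conjecture also records the stabilizer of each
character in a group of automorphisms, and the extended conjecture adds the
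cohomology class which obstructs extending the character to its stabilizer.
Dade introduced these refinements, and a last one called the inductive
conjecture, to make a reduction to simple groups possible. The reduction he
announced was never published.

Already the projective conjecture implies the McKay conjecture, now a theorem
\cite{CS}, and Alperin's weight conjecture, for which a proof has been
announced \cite{OAI}. For Dade's conjectures themselves, the known reductions
pass through Sp\"ath's Character Triple Conjecture \cite{Spaeth}. This asks
for bijections which respect both Clifford theory and block induction. It
implies the extended conjecture, and Rossi \cite{Rossi} proved that it holds
for all finite groups once it holds for the quasi-simple ones. Verifications
for particular groups, on the other hand, often establish the invariant
conjecture and reach the stronger forms only because the outer automorphism
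group is cyclic. The Ree groups ${}^2F_4(2^{2n+1})$, treated by Himstedt and
Huang \cite{HH}, are a typical case.

Here we prove the converse of Sp\"ath's implication: the extended conjecture
for all finite groups implies the Character Triple Conjecture for all finite
groups. It is enough to assume it for the groups $M$ such that $M/Z(M)$ is
almost simple. So Dade's own conjecture has a reduction theorem. In fact, much
less is needed. If the socle $S$ of $M/Z(M)$ has a cyclic outer automorphism
group, the projective conjecture for $M$ suffices. For every other $S$ the
invariant conjecture suffices, unless
\[
S=\PSL_n(r^f),\quad r \text{ prime, and } \langle -1,r\rangle\le
\bigl(\Z/\gcd(n,r^f-1)\Z\bigr)^\times \text{ is not cyclic.}
\]
We call these linear groups \emph{critical}. For them $n\ge 8$ and $f$ is
even. The precise statement is Theorem~\ref{thm:main}. It is an equivalence:
we do not prove Dade's conjecture itself, and we do not know whether the
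invariant form also suffices for the critical groups.

Our method is to count extensions of characters. Let $N$ be normal in $M$
with abelian quotient. A character of $M$ restricts irreducibly to $N$ exactly
when no nontrivial linear character of $M/N$ fixes it under multiplication.
We realize these multiplications by automorphisms of $M$, so that the
invariant conjecture counts such characters. Applying this in a suitable
central extension isolates one block isomorphism class of character triples
at a time.

Several ingredients are borrowed. Linear characters act alongside
automorphisms in Sp\"ath's criterion for the inductive McKay condition
\cite{Spaeth12}. That criterion needs further conditions on stabilizers and
extensions, which our count avoids. We control blocks through Dade's graded
centralizer algebra \cite{DadeExt} and the class sum criterion of \cite{NS}
and \cite{Spaeth}. The passage from chains in $M$ to chains in $N$ follows the
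cancellation arguments of \cite{ER} and \cite{Robinson}. Rossi's theorem is
used for the induction, and the classification of finite simple groups enters
our argument through the structure of $\Out(S)$.

Section~\ref{sec:conj} states the conjectures. Section~\ref{sec:lemmas}
contains lemmas on outer automorphism groups and on blocks. In
Section~\ref{sec:action} we count extensions by means of automorphisms, and in
Section~\ref{sec:main} we prove the main theorem.

\section{Dade's Conjectures}\label{sec:conj}

We fix a prime $p$, and all groups are finite. Let $R$ be the localization of
the ring of algebraic integers at a maximal ideal containing $p$, let $\F$ be
its residue field, and let ${}^*$ denote reduction to $\F$. For
$\chi\in\Irr(H)$ we write $\bl(\chi)$ for its $p$-block and $d(\chi)$ for its
defect, so that $p^{d(\chi)}=|H|_p/\chi(1)_p$. Block induction is meant in the
sense of Brauer.

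Let $G\unlhd A$, and let $Z\le Z(G)$ be a $p$-subgroup normalized by $A$. A
\emph{chain} of length $|\sigma|=n$ in $G$ is a sequence
\[
\sigma\colon\ Z=P_0<P_1<\dots<P_n
\]
of $p$-subgroups of $G$. For $H\le A$, let $H_\sigma$ be its stabilizer in
$H$. The chain is \emph{normal} if every $P_i$ is normal in $P_n$, and
$\cN(G)$ is the set of normal chains. If $\sigma$ is normal and
$G\le K\le A$, then $P_nC_K(P_n)\le K_\sigma\le N_K(P_n)$, so that every block
of $K_\sigma$ induces to $K$.

We use two standard facts about a sum $\sum(-1)^{|\sigma|}s(A_\sigma)$ over
$A$-orbits of chains, where $s$ is a function on the conjugacy classes of
subgroups of $A$. It has the same value for all chains, for normal chains and
for radical chains \cite{KR}, \cite{Dade1}. Also, the analogous sum for the
chains in an $A$-poset depends only on the equivariant homotopy type of the
poset \cite{TW}. We state all conjectures with normal chains. For the
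Character Triple Conjecture this is allowed by
\cite[Proposition~6.10]{Spaeth}.

A \emph{pair} is $x=(\sigma,\vartheta)$ with $\sigma\in\cN(G)$ and
$\vartheta\in\Irr(G_\sigma)$. Its sign is $\varepsilon(x)=(-1)^{|\sigma|}$,
its stabilizer in $H\le A$ is $H_x$, and its $G$-orbit is $[x]$. The
stabilizer of $[x]$ in $A/G$ is $U(x):=GA_x/G\cong A_x/G_\sigma$. Let
$\alpha(x)\in H^2(U(x),\C^\times)$ be the obstruction to extending
$\vartheta$ to $A_x$. For a block $B$ of $G$ and $d\ge0$ put
\[
\cX^d(B):=\{[(\sigma,\vartheta)] \mid \bl(\vartheta)^G=B,\ d(\vartheta)=d\}.
\]

\medskip

\noindent{\bf Dade's Conjectures} (\cite{Dade2}, \cite{Dade29})\enspace
{\it Suppose that $Z=O_p(G)$ is central in $A$, that $\lambda\in\Irr(Z)$, and
that the defect groups of $B$ properly contain $Z$. Then
$\sum\varepsilon(x)=0$, where the sum is taken over
\begin{enumerate}
\item[(P)] all $[x]\in\cX^d(B)$ whose character lies over $\lambda$;
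\item[(I)] those among them with $U(x)=U$, for any given $U\le A/G$;
\item[(E)] those among them with $U(x)=U$ and $\alpha(x)=\alpha$, for any
given $U$ and $\alpha$.
\end{enumerate}}

\medskip

These are the projective, the invariant projective and the extended
projective conjecture. We say that $G$ satisfies one of them if it holds for
all choices of the other data. Clearly (E) implies (I), and (I) implies (P).
For $Z=1$, (I) is the conjecture considered in \cite{HH}.

Let $x=(\sigma,\vartheta)$ and $y=(\rho,\chi)$ be pairs with $GA_x=GA_y=J$.
The character triples $(A_x,G_\sigma,\vartheta)$ and $(A_y,G_\rho,\chi)$ are
\emph{$G$-block isomorphic} \cite[Definition~3.6]{Spaeth} if there are
projective representations $\cP$ and $\cP'$ associated with them such that:
\begin{enumerate}
\item[(a)] $\cP$ and $\cP'$ have the same factor set, regarded as a factor set
of $J/G$;
\item[(b)] each element of $C_A(G)$ acts by the same scalar in $\cP$ and
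$\cP'$;
\item[(c)] if $G\le K\le J$ and $\cQ$ is an irreducible projective
representation of $K/G$ with the inverse factor set, then the characters of
$K_x$ and $K_y$ afforded by $\cQ\otimes\cP$ and $\cQ\otimes\cP'$ lie in blocks
which induce to the same block of $K$.
\end{enumerate}
Sp\"ath also requires $C_J(D)\le A_x$ for a defect group $D$ of
$\bl(\vartheta)$, and likewise for $y$. For normal chains this is automatic,
since $D$ contains the last term of $\sigma$ and $J_\sigma=A_x$.

\medskip

\noindent{\bf Character Triple Conjecture} (\cite[Conjecture~6.3]{Spaeth})\enspace
{\it Suppose that the defect groups of $B$ properly contain $Z$. Then there is
a sign-reversing $A_B$-equivariant bijection between the elements of sign $+1$
and of sign $-1$ in $\cX^d(B)$, under which corresponding character triples
are $G$-block isomorphic.}

\medskip

It holds for $G$ if it holds for all $A$, $Z$, $B$ and $d$. By (a) and (b) it
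implies (E). We need the following result \cite[Theorem~A]{Rossi}. Rossi works
with a more general formulation, and he shows that it is equivalent to the one
above.

\begin{theorem}[Rossi]\label{thm:rossi}
If the Character Triple Conjecture holds for every covering group of every
non-abelian simple group involved in $G$, then it holds for $G$.
\end{theorem}

\section{Notation and Lemmas on Automorphisms and Blocks}\label{sec:lemmas}

\begin{lemma}\label{la:out}
Let $S$ be a non-abelian simple group and $W\le\Out(S)$. Then $W$ has an
abelian normal subgroup $V$ such that $W/V$ has cyclic Sylow subgroups if $S$
is not critical, and $W/V$ is abelian if $S$ is critical.
\end{lemma}

\pf Both properties pass to subgroups, so let $W=\Out(S)$. This group is
abelian if $S$ is alternating, sporadic or the Tits group. Otherwise
\cite[Theorem~2.5.12]{GLS} gives $W=\Delta\rtimes\Phi\Gamma$, where $\Delta$,
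$\Phi$ and $\Gamma$ consist of the diagonal, field and graph automorphisms.

If $S$ has type $D_n$ with $n$ even, take $V=\Delta\times\Phi$. The quotient is
$S_3$ for $n=4$ and has order $2$ for $n>4$. In all other cases $\Delta$ is
cyclic and $\Phi\Gamma$ is abelian. Then $V=C_W(\Delta)$ is abelian, and $W/V$
embeds into $(\Z/|\Delta|\Z)^\times$. This quotient is cyclic if
$|\Delta|\le4$ or if $\Phi\Gamma$ is cyclic. The only groups left are
$\PSL_n(r^f)$ with $n\ge3$. For these $|\Delta|=\gcd(n,r^f-1)$, and the image
of $W/V$ is $\langle-1,r\rangle$. \pfend

Recall that an invariant irreducible character of a normal subgroup extends if
the quotient has cyclic Sylow subgroups \cite[(11.22), (11.31)]{Isaacs}.

We keep the notation of Section~\ref{sec:conj}. For an element $z$ of $RA$ or
$\F A$, let $z_\sigma$ be obtained by deleting all terms outside $A_\sigma$.
The sums of the $G$-conjugacy classes in $A$ form a basis of $C_{RA}(G)$ and
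of $C_{\F A}(G)$.

\begin{lemma}\label{la:omega}
Let $\sigma\in\cN(G)$ with $A=GA_\sigma$, and let $\psi\in\Irr(A_\sigma)$
restrict irreducibly to $G_\sigma$. For $z\in C_{RA}(G)$, the element
$z_\sigma$ acts in a representation affording $\psi$ as a scalar
$\omega_\psi(z)\in R$. The induced map
$\omega_\psi^*\colon C_{\F A}(G)\to\F$ is an $A$-invariant algebra
homomorphism. For $G\le K\le A$, its restriction to $Z(\F K)$ is the central
character of $\bl(\psi_{K_\sigma})^K$.
\end{lemma}

\pf Realize $\psi$ over $R$. By Schur's lemma, $C_{RA_\sigma}(G_\sigma)$ acts
by scalars, and so we obtain a homomorphism
$\pi\colon C_{\F A_\sigma}(G_\sigma)\to\F$. Let $P$ be the last term of
$\sigma$ and let $z\in C_{\F A}(G)$. Since $C_A(P)\le A_\sigma$, the
difference $z_\sigma-\mathrm{Br}_P(z)$ is a combination of sums of nontrivial
$P$-orbits. It therefore lies in the kernel of
$\F A_\sigma\to\F[A_\sigma/P]$, which is nilpotent. So
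$\omega_\psi^*=\pi\circ\mathrm{Br}_P$ is multiplicative. It is invariant under
$A_\sigma$ and under $G$, hence under $A$. The last statement is the
definition of block induction. \pfend

Now let $GC_A(G)\le J\le A$, and let $x=(\sigma,\vartheta)$ be a pair such that
$J$ fixes $[x]$. Then $J=GJ_x$ and $J_x=J_\sigma$. Choose a projective
representation $\cP$ of $J_x$ associated with $\vartheta$, whose factor set
takes values in the roots of unity. Any other choice is similar to the product
of $\cP$ with a function from $J/G$ to the roots of unity. For $g\in J$ we have
\[
\sum_{h\in g^G\cap J_x}\cP(h)=\omega_\cP(g)\cdot\mathrm{id}
\qquad\text{with } \omega_\cP(g)\in R.
\]
For two such pairs we write $x\approx_J y$ if $\cP$ and $\cP'$ can be chosen to
satisfy (a), (b) and
\begin{enumerate}
\item[(c$'$)] $\omega_\cP(g)^*=\omega_{\cP'}(g)^*$ for all $g\in J$.
\end{enumerate}
Multiplying $\cP$ and $\cP'$ by the same function, we may prescribe one of
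them. So $\approx_J$ is an equivalence relation. It depends only on the
$G$-orbits, and it is compatible with conjugation by $A$ and with shrinking
$J$. We call a set of orbits \emph{balanced} if its signs add up to zero.

\begin{lemma}\label{la:criterion}
Let $B$ be $A$-invariant. Suppose that for every $J$ with $GC_A(G)\le J\le A$,
every $\approx_J$-class of $J$-fixed elements of $\cX^d(B)$ is balanced. Then
there is a bijection as required by the Character Triple Conjecture.
\end{lemma}

\pf Step 1: (c$'$) implies (c). Let $K$ and $\cQ$ be as in (c), with $\cQ$
realized over $R$. Let a conjugacy class of $K$ be the union of the
$G$-classes of $g_1,\dots,g_m$. The sum of its elements in $K_x$ acts in
$\cQ\otimes\cP$ as
$\bigl(\sum_i\omega_\cP(g_i)\cQ(g_iG)\bigr)\otimes\mathrm{id}$. This is a
scalar matrix, and by (c$'$) the reduction of the scalar is the same for
$\cP'$. So the two induced blocks have the same central character.

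\smallskip

\noindent Step 2: For a $\approx_J$-class $\xi$, let $\xi^\circ$ consist of the
elements of $\xi$ whose stabilizer in $A$ is exactly $J$. The complement
$\xi\setminus\xi^\circ$ is a disjoint union of sets $\xi_1^\circ$, where the
$\xi_1$ are classes for groups properly containing $J$. By downward induction
on $J$, every $\xi^\circ$ is balanced.

\smallskip

\noindent Step 3: The nonempty sets $\xi^\circ$ partition $\cX^d(B)$ and are
permuted by $A$. The stabilizer of $\xi^\circ$ normalizes $J$, and its quotient
by $J$ acts freely on $\xi^\circ$. So there is a bijection between the two
halves of $\xi^\circ$ which commutes with this stabilizer. Choose one for a
representative of each $A$-orbit of such sets, and transport it by $A$.
Step~1 completes the proof. \pfend

\begin{lemma}\label{la:defect}
Let $N\unlhd M$, and let $Z\le N\cap Z(M)$ be a $p$-subgroup. Let $\tau$ be a
normal chain in $M$, starting at $Z$, and let $b$ be a block of $M_\tau$. If
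the defect groups of $b^M$ meet $N$ in more than $Z$, then so do those of $b$.
\end{lemma}

\pf We use Brauer pairs \cite{AB}. Let $(D_1,f)$ be a maximal $b$-Brauer pair
of $M_\tau$. The group $D_1$ contains the last term of $\tau$, so
$C_M(D_1)\le M_\tau$. Hence $(D_1,f)$ is a $b^M$-Brauer pair of $M$, and it
lies in a maximal one $(D,g)$. Define $X\le D\cap N$ by
$X/Z=C_{(D\cap N)/Z}(D_1)$. Then $X>Z$. Moreover $X$ normalizes every subgroup
between $Z$ and $D_1$, so $X\le M_\tau$. There is a Brauer pair
$(D_1X,f')\le(D,g)$, and $(D_1,f)$ is normal in it. This is also an inclusion
of Brauer pairs of $M_\tau$. By maximality, $X\le D_1$. \pfend

\section{Action of Automorphisms on Irreducible Characters}\label{sec:action}

In this section we make the following assumptions.
\begin{enumerate}
\item[(1)] $G\unlhd A$ is quasi-simple and $S=G/Z(G)$. The group $C=C_A(G)$ is
cyclic and central in $A$, and $\nu$ is a faithful linear character of $C$. We
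put $N=GC$ and $W=A/N\le\Out(S)$, and assume that $|W|$ divides $|C|$. All
chains start at $Z=O_p(C)$.
\item[(2)] $V$ is an abelian normal subgroup of $W$ such that $W/V$ is abelian
or has cyclic Sylow subgroups, and $M$ is its preimage in $A$.
\item[(3)] $\sigma_0\in\cN(N)$ satisfies $A=NA_{\sigma_0}$, and
$\psi_0\in\Irr(A_{\sigma_0})$ lies over $\nu$. Its restriction $\vartheta_0$ to
$N_{\sigma_0}$ is irreducible, and the defect groups of
$B_0:=\bl(\vartheta_0)^N$ properly contain $Z$.
\end{enumerate}
The group $M/C$ is almost simple with socle $S$. So $Z(M)=C$ and $O_p(M)=Z$.
Let $\eta_0$ be the restriction of $\psi_0$ to $M_{\sigma_0}$ and
$B_1:=\bl(\eta_0)^M$. Both $B_0$ and $B_1$ are $A$-invariant, and $B_1$ covers
$B_0$. The defect groups of a block covering $B_0$ meet $N$ in defect groups of
$B_0$ \cite[Theorem~9.26]{Navarro}, so they properly contain $Z$.

Let $\sigma\in\cN(N)$, and let $\vartheta\in\Irr(N_\sigma)$ lie over $\nu$. We
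say that $\vartheta$ is \emph{matched} if $A=NA_\sigma$,
$d(\vartheta)=d(\vartheta_0)$, and $\vartheta$ has an extension $\psi$ to
$A_\sigma$ with $\omega_\psi^*=\omega_{\psi_0}^*$ on $C_{\F A}(N)$. Our aim is
to count the matched characters.

For $C\le H\le A$, put $s(H)=0$ unless $A=NH$. If $A=NH$, let $s(H)$ be the
number of $\eta\in\Irr(H\cap M)$ over $\nu$ such that
\begin{enumerate}
\item[(i)] $\eta$ extends to $H$ and restricts irreducibly to $H\cap N$;
\item[(ii)] $d(\eta)=d(\eta_0)$, and $\bl(\eta)^M$ is defined and equal to
$B_1$.
\end{enumerate}
This function is constant on conjugacy classes of subgroups of $A$.

\begin{proposition}\label{prop:matched}
There is an integer $\kappa\ge1$ such that, for every $\sigma\in\cN(N)$, the
number $s(A_\sigma)$ is $\kappa$ times the number of matched characters of
$N_\sigma$.
\end{proposition}

\pf We may assume $A=NA_\sigma$.

\smallskip

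\noindent Step 1: If $\eta$ is counted by $s(A_\sigma)$, then
$\vartheta=\eta_{N_\sigma}$ is matched.

\noindent We have $d(\vartheta)=d(\vartheta_0)$, since
$|M_\sigma:N_\sigma|=|V|$. Let $\psi$ be an extension of $\eta$ to $A_\sigma$.
By (ii) and Lemma~\ref{la:omega}, the homomorphisms $\omega:=\omega_\psi^*$ and
$\omega_0:=\omega_{\psi_0}^*$ agree on $Z(\F M)$. In particular both take the
value $1$ on the block idempotent $e$ of $B_0$. So it is enough to compare them
on the $W$-graded algebra
\[
\cZ=C_{\F A}(N)e=\bigoplus_{w\in W}\cZ_w.
\]
The subalgebra $\cZ_1=Z(\F N)e$ is local and central in $\cZ$, so $\omega$ and
$\omega_0$ agree on it. If $z\in\cZ_w$, then $z^{|W|}\in\cZ_1$, and hence $z$
is a unit or nilpotent. The elements $w$ for which $\cZ_w$ contains a unit
$u_w$ form a normal subgroup $W_1$ of $W$. Both homomorphisms vanish on
$\cZ_w$ for $w\notin W_1$, while $\cZ_w=\cZ_1u_w$ for $w\in W_1$. Hence there
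is a homomorphism $\beta\colon W_1\to\F^\times$ with
\[
\omega(z)=\beta(w)\,\omega_0(z)\qquad(w\in W_1,\ z\in\cZ_w).
\]
It is $W$-invariant, because $\omega$ and $\omega_0$ are $A$-invariant.

Let $w\in W_1\cap V$ and $m\in M$. As $V$ is abelian, $(u_w)^m=zu_w$ with
$z\in\cZ_1$. The invariance of $\omega_0$ gives $\omega_0(z)=1$, so $z-e$ lies
in the radical of $\cZ_1$. For a sufficiently large power $k$ of $p$, the
element $u_w^k$ is therefore fixed by $M$, and it belongs to $Z(\F M)$. Hence
$\beta(w)^k=1$, and so $\beta(w)=1$.

Thus $\beta$ is the reduction of a $W$-invariant linear character of
$W_1V/V$. By assumption (2), this character extends to a linear character
$\chi$ of $W/V$. Then $\psi\chi^{-1}$ is an extension of $\vartheta$ with
$\omega_{\psi\chi^{-1}}^*=\omega_0$.

\smallskip

\noindent Step 2: Let $\vartheta$ be matched by means of $\psi$, and put
$\eta=\psi_{M_\sigma}$. By Gallagher's theorem, the extensions of $\vartheta$
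to $M_\sigma$ are the distinct characters $\eta\chi$ with $\chi\in\Irr(V)$.
Such a character extends to $A_\sigma$ if and only if $\chi$ extends to $W$.
Write $z\in Z(\F M)$ as $\sum_{v\in V}z_v$ according to the cosets of $N$. The
central character of $\bl(\eta\chi)^M$ maps $z$ to
$\sum_v\chi(v)^*\omega_{\psi_0}^*(z_v)$. So the set of those $\chi$ for which
$\eta\chi$ is counted depends neither on $\sigma$ nor on $\vartheta$. It
contains the trivial character. Let $\kappa$ be its size. \pfend

\begin{proposition}\label{prop:auto}
Suppose that $M$ satisfies {\rm(E)}, or that $M$ satisfies {\rm(I)} and $W/V$
has cyclic Sylow subgroups. Then
\[
\sum_{\sigma\in\cN(M)/A}(-1)^{|\sigma|}s(A_\sigma)=0.
\]
\end{proposition}

\pf Step 1: A group $E$ containing $A$. Let $\cY$ be the abelian group of all
functions $f\colon W\to C$ for which there is $\chi_f\in\Hom(V,C)$ with
\[
f(vw)=\chi_f(v)f(w)\qquad(v\in V,\ w\in W).
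\]
The map $f\mapsto\chi_f$ is onto $\Hom(V,C)$. Let $\cY_0$ be its kernel. The
group $A$ acts on $\cY$ by $({}^af)(w)=f(\bar a^{-1}w)$, where $\bar a$ is the
image of $a$ in $W$. Identify $C$ with the constant functions and put
\[
E:=(\cY\rtimes A)/\{(c^{-1},c)\mid c\in C\}.
\]
Then $A$ and $\cY$ embed into $E$, the group $C$ is central in $E$, and
\[
fmf^{-1}=\chi_f(\bar m)\,m\qquad(f\in\cY,\ m\in M).
\]
So $M\unlhd E$. If $m$ is a $p$-element, then $\chi_f(\bar m)\in Z$. Hence
$\cY$ fixes every chain in $M$. It acts on the characters of $M_\sigma$ over
$\nu$ through multiplication by the linear characters of $V$. All of these
occur, since $|V|$ divides $|C|$.

\smallskip

\noindent Step 2: Stabilizers. We apply the conjecture to $M\unlhd E$, the
block $B_1$, the defect $d(\eta_0)$ and the character $\nu_Z$. Let
$x=(\sigma,\eta)$ be a pair for these data. The block $B_1$ determines the
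action of $O_{p'}(C)$, so $\eta$ lies over $\nu$.

The group $U(x)$ contains $A/M$ if and only if $A=MA_\sigma$ and $\eta$ is
$A_\sigma$-invariant. In this case $\alpha(x)$ is trivial on $A/M$ if and only
if $\eta$ extends to $A_\sigma$.

The stabilizer of $[x]$ in $\cY$ is $\cY_0$ if and only if no nontrivial
$\chi\in\Irr(V)$ satisfies $\eta\chi=\eta$. Since $V$ is abelian, the number of
such fixing characters, the trivial one included, is
$|M:NM_\sigma|\,[\eta_{N_\sigma},\eta_{N_\sigma}]$. So the condition says that
$M=NM_\sigma$ and that $\eta_{N_\sigma}$ is irreducible.

The displayed sum is therefore the sum of the signs of those $[x]$ for which
\[
A/M\le U(x),\qquad U(x)\cap(\cY M/M)=\cY_0M/M,\qquad \alpha(x)|_{A/M}=1.
\]
It vanishes by (E). If $A/M\cong W/V$ has cyclic Sylow subgroups, the third
condition is automatic, and (I) is enough. \pfend

We have to pass from chains in $M$ to chains in $N$. We do this at the same
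time for a second function, which is defined when $M=A$. For $d\ge0$ and
$C\le H\le A$, let $s_d(H)$ be the number of $\eta\in\Irr(H)$ over $\nu$ such
that $d(\eta)=d$, and $\bl(\eta)^A$ is defined and covers $B_0$.

\begin{proposition}\label{prop:cancel}
Suppose that the Character Triple Conjecture holds for the covering groups of
all non-abelian simple groups which are involved in proper subgroups of $S$.
Let $h=s$, or let $M=A$ and $h=s_d$. Then
\[
\sum_{\sigma\in\cN(M)/A}(-1)^{|\sigma|}h(A_\sigma)=
\sum_{\sigma\in\cN(N)/A}(-1)^{|\sigma|}h(A_\sigma).
\]
\end{proposition}

\pf Step 1: We compute the left side with arbitrary chains in $M$. The terms
$P$ of a chain which satisfy $P\cap N=Z$ form an initial segment $\tau$. Let
$Q$ be its last term. Since $Q/Z$ embeds into $V$, the chain $\tau$ is normal,
and $N_\tau=\{n\in N\mid[n,Q]\le Z\}$. The remaining terms form a chain in the
poset of all $p$-subgroups $P$ of $M$ with $Q\le P$ and $P\cap N>Z$.

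This poset is $A_\tau$-equivariantly homotopy equivalent to the poset of
$p$-subgroups $T$ of $N_\tau$ with $T>Z$, by means of $P\mapsto P\cap N_\tau$
and $T\mapsto TQ$. Indeed, $Q$ centralizes a nontrivial element of
$(P\cap N)/Z$, so that $P\cap N_\tau>Z$. Furthermore $(P\cap N_\tau)Q\le P$ and
$TQ\cap N_\tau=T$. The left side is therefore
\[
\sum_{\tau/A}(-1)^{|\tau|}\,\Sigma_\tau,\qquad\text{where}\quad
\Sigma_\tau:=\sum_{\rho\in\cN(N_\tau)/A_\tau}(-1)^{|\rho|}h((A_\tau)_\rho).
\]
The chain $\tau$ of length $0$ gives the right side. It remains to prove
$\Sigma_\tau=0$ for $|\tau|>0$.

\smallskip

\noindent Step 2: Let $|\tau|>0$ and $H=A_\tau$. The nontrivial subgroup
$QC/C$ of the almost simple group $M/C$ does not centralize $N/C\cong S$. So
$N_\tau/C$ is a proper subgroup of $S$. By Theorem~\ref{thm:rossi}, the
Character Triple Conjecture holds for $N_\tau\unlhd H$.

For a pair $y=(\rho,\vartheta)$ of $N_\tau$, let $h(y)$ be the number of
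characters $\eta$ which are counted by $h(H_\rho)$ and lie over $\vartheta$.
Then $\Sigma_\tau=\sum\varepsilon(y)h(y)$, where $y$ runs through
representatives of the $H$-orbits of pairs.

Suppose that $h(y)\ne0$, and let $\eta$ be a character counted by $h(y)$. The
block $\bl(\eta)^{M_\tau}$ covers $b:=\bl(\vartheta)^{N_\tau}$, because the two
central characters agree on $Z(\F N_\tau)\cap Z(\F M_\tau)$. It induces to a
block of $M$ covering $B_0$. By Lemma~\ref{la:defect} and
\cite[Theorem~9.26]{Navarro}, the defect groups of $b$ properly contain $Z$. So
the Character Triple Conjecture applies to every block $b$ which contributes
to $\Sigma_\tau$. It is now enough to show that $h(y)=h(y')$ whenever $y$ and
$y'$ correspond under its bijection.

\smallskip

\noindent Step 3: Let $\cP$ and $\cP'$ give the block isomorphism for $y$ and
$y'$. The two pairs have the same defect and the same block $b$, and their
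$N_\tau$-orbits have the same stabilizer in $H$. By (b), one lies over $\nu$ if
and only if the other does.

Let $h=s$. Both numbers are zero unless $A=NH$ and $H$ fixes the two orbits.
If these conditions hold, then the characters over $\vartheta$ which satisfy
(i) are the restrictions to $(M_\tau)_\rho$ of the characters afforded by
$\cQ\otimes\cP$. Here $\cQ$ runs through the projective representations of
$H/N_\tau$ of degree $1$ with the inverse factor set. Replacing $\cP$ by $\cP'$
gives a bijection onto the corresponding characters for $y'$. It preserves
defects. By (c) it preserves the induced block of $M_\tau$, and hence that of
$M$.

Let $h=s_d$, and let $e$ be the block idempotent of $B_0$. For $\eta$ over
$\vartheta$, the central character of $\bl(\eta)^A$ takes at $e$ the value
which the central character of $b$ takes at $e_\tau$. So the condition of
covering $B_0$ depends only on $b$. By the Clifford correspondence, it remains
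to count the characters of $H_y$ over $\vartheta$ of defect $d$. The map
$\cQ\otimes\cP\mapsto\cQ\otimes\cP'$ shows that their number is the same for
$y'$. \pfend

\begin{proposition}\label{prop:cyclic}
Keep the hypothesis of Proposition~\ref{prop:cancel}. Suppose that $W$ is
cyclic, and that all groups between $N$ and $A$ satisfy {\rm(P)}. Then, for
$V=1$,
\[
\sum_{\sigma\in\cN(N)/A}(-1)^{|\sigma|}s(A_\sigma)=0.
\]
\end{proposition}

\pf Consider the $N$-orbits of the pairs $x=(\sigma,\vartheta)$ of $N$ with
$\bl(\vartheta)^N=B_0$ and $\vartheta$ over $\nu$. Let $W_x$ be the stabilizer
of $[x]$ in $W$. For $K\le W$ define a polynomial
\[
m_K(t):=\sum_{[x]\,:\,K\le W_x}\varepsilon(x)\,t^{d(\vartheta)}.
\]
Since $W$ is cyclic, invariant characters extend. So the sum in the statement
is a coefficient of $m_W$. We prove $m_W=0$ by induction on $|W|$. The
assumptions of this section pass to the groups between $N$ and $A$, so we may
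assume that $m_K=0$ for $K<W$.

Sum (P) over the blocks of $A$ which cover $B_0$, and apply
Proposition~\ref{prop:cancel} with $M=A$. We get
$\sum_{\sigma\in\cN(N)/A}(-1)^{|\sigma|}s_d(A_\sigma)=0$ for all $d$. Write
$|K|_p=p^{v(K)}$. There are $|W_x|$ irreducible characters of $A_\sigma$ over
$\vartheta$, all of defect $d(\vartheta)+v(W_x)$, and the $W$-orbit of $[x]$
has length $|W:W_x|$. Hence
\[
\sum_{[x]}\varepsilon(x)\,|W_x|^2\,t^{d(\vartheta)+v(W_x)}=0.
\]
With the M\"obius function $\mu$, put
$g_K(t):=\sum_{L\le K}\mu(|K:L|)\,|L|^2t^{v(L)}$. The last equation becomes
$\sum_{K\le W}g_Km_K=0$, that is, $g_Wm_W=0$. Finally
$g_W(1)=|W|^2\prod_\ell(1-\ell^{-2})\ne0$, where $\ell$ runs through the prime
divisors of $|W|$. \pfend

\section{Dade's Conjectures and the Character Triple Conjecture}\label{sec:main}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $p$ be a prime. Let $\mathcal S$ be a class of non-abelian simple groups
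which contains every non-abelian simple group involved in one of its members.
The following statements are equivalent.
\begin{enumerate}
\item[(i)] The Character Triple Conjecture holds for every finite group whose
non-abelian composition factors lie in $\mathcal S$.
\item[(ii)] Dade's extended projective conjecture {\rm(E)} holds for every
such group.
\item[(iii)] Whenever $M/Z(M)$ is almost simple with socle $S\in\mathcal S$,
the group $M$ satisfies
\[
\begin{cases}
\text{\rm(P)} & \text{if $\Out(S)$ is cyclic,}\\
\text{\rm(E)} & \text{if $S$ is critical,}\\
\text{\rm(I)} & \text{otherwise.}
\end{cases}
\]
\end{enumerate}
\end{theorem}

\pf We noted in Section~\ref{sec:conj} that (i) implies (ii). Since $\Out(S)$
is solvable, (ii) implies (iii). Assume (iii). By Theorem~\ref{thm:rossi}, it
is enough to prove the Character Triple Conjecture for the covering groups $G$
of each $S\in\mathcal S$. We use induction on $|S|$, so that the hypothesis of
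Proposition~\ref{prop:cancel} holds. Let $A$, $Z$, $B$ and $d$ be as in the
conjecture. We may assume that $B$ is $A$-invariant.

\smallskip

(a) \emph{We may assume that $Z=O_p(G)$.} Otherwise, for a chain $\sigma$, let
$P_i$ be the last term which does not contain $O_p(G)$. Insert $P_iO_p(G)$
after $P_i$ if it is absent, and delete it if it is present. As $O_p(G)$ is
central in $G$ and normal in $A$, this is an $A$-equivariant involution of
$\cN(G)$. It changes signs and preserves stabilizers, so it gives the required
bijection.

By Lemma~\ref{la:criterion}, we now have to show that each $\approx_J$-class
$\xi$ in $\cX^d(B)$ is balanced. We replace $A$ by $J$. By (b) of
Section~\ref{sec:conj}, all members of $\xi$ lie over the same $A$-invariant
character $\zeta$ of $Z(G)$.

\smallskip

(b) \emph{We may assume that $\zeta$ is faithful.} Let $L=\ker\zeta$, and use
bars for images modulo $L$. The pairs of $G$ over $\zeta$ correspond to the
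pairs of $\bar G$ over $\bar\zeta$, and all defects change by the same
constant. The block $B$ dominates a unique block $\bar B$ of $\bar G$, whose
defect groups are the images of those of $B$
\cite[Theorems~9.9 and~9.10]{Navarro}. They properly contain $O_p(\bar G)$.
Since $G$ is perfect, $C_{\bar A}(\bar G)=C_A(G)/L$. For $g\in A$ we have
\[
\omega_\cP(g)=|\{c\in L\mid cg\in g^G\}|\cdot\omega_{\bar\cP}(\bar g).
\]
Taking $g\in G$, we see that a pair belongs to $B$ if and only if its image
belongs to $\bar B$. Taking all $g\in A$, we see that $\xi$ is a union of
$\approx_{\bar A}$-classes. So it is enough to treat $\bar G\unlhd\bar A$.

\smallskip

(c) \emph{A central extension.} Fix $[x_0]\in\xi$ with
$x_0=(\sigma_0,\vartheta_0)$, and an associated projective representation
$\cP_0$ of $A_{\sigma_0}$. Let $\alpha$ be its factor set, inflated from $A/G$
to $A$. Choose a finite group $\Lambda$ of roots of unity which contains the
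values of $\alpha$ and has order divisible by $|A|$. Let $\hat A$ be the set
$A\times\Lambda$ with the multiplication
\[
(a,u)(b,v)=(ab,\,uv\,\alpha(a,b)).
\]
Then $G\times1$ is a normal subgroup, which we identify with $G$. The map
$(a,u)\mapsto u\cP_0(a)$ is a representation of $\hat A_{\sigma_0}$. Let
$\psi_0$ be its character. The group $C_{\hat A}(G)$ acts in this
representation through a linear character $\nu$, and $\nu$ is invariant under
$G\hat A_{\sigma_0}=\hat A$. As $\zeta$ is faithful, $G\cap\ker\nu=1$.

Put $\tilde A=\hat A/\ker\nu$. Then $G$ embeds into $\tilde A$ as a normal
subgroup, and $C:=C_{\tilde A}(G)=C_{\hat A}(G)/\ker\nu$. This group is cyclic
and central in $\tilde A$, and $|\Lambda|$ divides $|C|$. Put $N=GC$ and
$W=\tilde A/N$. The map $P\mapsto PO_p(C)$ identifies the chains in $G$ with
the chains in $N$ starting at $O_p(C)$. Restriction identifies the irreducible
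characters of $N_\sigma$ over $\nu$ with those of $G_\sigma$ over $\zeta$, and
it changes all defects by the same constant. The block of $N$ induced from
$\psi_0|_{N_{\sigma_0}}$ covers $B$, so its defect groups properly contain
$O_p(C)$. Thus assumptions (1) and (3) of Section~\ref{sec:action} hold for
$\tilde A$.

Let $x=(\sigma,\vartheta)$ be a pair whose orbit is fixed by $A$. Consider the
projective representations $\cP$ associated with $\vartheta$ which have the
same factor set as $\cP_0$ and the same scalars on $C_A(G)$. By means of
$(a,u)\mapsto u\cP(a)$, they correspond to the representations of
$\tilde A_\sigma$ over $\nu$ whose character $\psi$ extends $\vartheta$. The
$G$-class of $(g,u)$ is $g^G\times\{u\}$. It maps injectively into $\tilde A$,
since $G\cap\ker\nu=1$. So (c$'$) holds for $\cP$ and $\cP_0$ if and only if
$\omega_\psi^*=\omega_{\psi_0}^*$, and this equality implies
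$\bl(\vartheta)^G=B$. Hence $\xi$ is the set of orbits of the matched pairs.

\smallskip

(d) \emph{The count.} If $\Out(S)$ is cyclic, take $V=1$. Otherwise choose
$V\le W$ by Lemma~\ref{la:out}. Then assumption (2) of
Section~\ref{sec:action} holds as well. If $\tilde A=N\tilde A_\sigma$, then
the $\tilde A$-orbit of $\sigma$ is a single $G$-orbit. So
Proposition~\ref{prop:matched} gives
\[
\kappa\sum_{[x]\in\xi}\varepsilon(x)=
\sum_{\sigma\in\cN(N)/\tilde A}(-1)^{|\sigma|}s(\tilde A_\sigma).
\]
Statement (iii) applies to every group between $N$ and $\tilde A$. If
$\Out(S)$ is cyclic, the right side vanishes by
Proposition~\ref{prop:cyclic}. Otherwise it vanishes by
Propositions~\ref{prop:auto} and~\ref{prop:cancel}. Since $\kappa\ge1$, the
class $\xi$ is balanced. \pfend

\begin{corollary}
Let $p$ be a prime.
\begin{enumerate}
\item[(i)] If {\rm(E)} holds for all groups $M$ with $M/Z(M)$ almost simple,
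then {\rm(E)} and the Character Triple Conjecture hold for all finite groups.
\item[(ii)] Suppose that the Character Triple Conjecture fails for a covering
group of a non-abelian simple group $S$, and choose $|S|$ minimal. If {\rm(P)}
holds for all groups $M$ as in {\rm(i)}, then $\Out(S)$ is not cyclic. If
{\rm(I)} holds for all these groups, then $S$ is critical.
\end{enumerate}
\end{corollary}

\pf For (i), let $\mathcal S$ contain all non-abelian simple groups. For (ii),
let $\mathcal S$ consist of those involved in $S$. By minimality and
Theorem~\ref{thm:rossi}, condition (iii) of Theorem~\ref{thm:main} holds for
every socle in $\mathcal S$ other than $S$. So it fails for the socle $S$.
\pfend

\end{document}
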